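\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Kernel of the variation operator\\ and monodromy in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}

\def\C{\mathbb C}
\def\FF{\mathbb F}
\def\B{{\cal B}}
\def\T{{\cal T}}
\def\V{{\cal V}}
\def\Var{{\rm Var}}
\def\Hom{{\rm Hom}}
\def\tr{\mathop{\rm tr}}
\def\tb{{\rm tb}}
\def\colim{\mathop{\rm colim}}
\def\vf{\varphi}
\def\lra{\longrightarrow}
\newcommand{\kh}[1]{[\![#1]\!]}
\newcommand{\sh}[1]{\langle #1\rangle}

\begin{document}
\maketitle
\parskip=2mm

\begin{abstract}
Up to pseudo-isotopy, and up to topological isotopy, a diffeomorphism of a four-dimensional Milnor fiber is determined by its variation. We show that for smooth isotopy the kernel of the variation operator contains a nonabelian free group of monodromy diffeomorphisms, for every isolated singularity of multiplicity at least four. Consequently every vanishing sphere of such a singularity is topologically isotopic to infinitely many smoothly distinct vanishing spheres. We also find singularities that are not weighted homogeneous and whose monodromy has finite order topologically but infinite order smoothly. The proofs rest on a rigidity theorem for tori in Stein domains, which we obtain from Khovanov homology.
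\end{abstract}

\section{Introduction and the Results}

A polynomial $f:(\C^{n+1},0)\to(\C,0)$ with an isolated critical point defines an open book on a small sphere $S^{2n+1}$. Its page is the Milnor fiber $F$, and its monodromy $\vf$ is a diffeomorphism of $F$ that fixes $\partial F$ pointwise (see \cite{AGV}). The basic invariant of any diffeomorphism $\kappa$ that fixes the boundary is its variation
$$
\Var(\kappa):H_n(F,\partial F)\lra H_n(F),\qquad [z]\longmapsto[\kappa(z)-z].
$$
Durfee and Kauffman \cite{DK} and Stevens \cite{St} found that the cyclic covers of the sphere branched along $\partial F$ repeat periodically when $\Var(\vf^d)=0$ for some $d>0$. Kauffman and Krylov \cite{KK} explained this by computing what the variation forgets.

{\bf Theorem I} (Kauffman, Krylov). {\it For $n\ge3$ the group of pseudo-isotopy classes of diffeomorphisms of $F$ with zero variation maps onto $\Hom(H_n(F,\partial F),S\pi_n(SO(n)))$, and the kernel is the group of homotopy $(2n+1)$-spheres. For $n=2$ this group is trivial.}

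For $n\ge3$ pseudo-isotopy implies isotopy. From now on $n=2$. A diffeomorphism with zero variation is then also topologically isotopic to the identity relative to the boundary, by Orson and Powell \cite{OP}. The question that remains is that of smooth isotopy.

Let $G(f)\subset\pi_0{\rm Diff}(F,{\rm rel}~\partial)$ be the geometric monodromy group, which is generated by the Dehn twists along the vanishing spheres of $f$, and put
$$
K(f):=\{\kappa\in G(f)~|~\Var(\kappa)=0\}.
$$
For the simple singularities $K(f)$ is trivial, by simultaneous resolution. Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz studied other singularities by Seiberg--Witten theory. The following appears in \cite{KLMM1} for geometric genus one and in the preprint \cite{KLMM2} in general.

{\bf Theorem II}. {\it If $f$ is weighted homogeneous and not simple, then $\vf$ has infinite order in $\pi_0{\rm Diff}(F,{\rm rel}~\partial)$.}

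When $\partial F$ is a rational homology sphere this gives an infinite cyclic subgroup of $K(f)$. Its generator is a twist along the boundary, so it is central and preserves the isotopy class of every closed surface. The same authors conjecture in \cite{KLMM2} that $\vf$ has infinite order for every singularity that is not simple, and in \cite{KLMM3} they detect further exotic products of Dehn twists by a mod 2 invariant. We do not use these results. Our main theorem is

\noindent{\bf Theorem 3.} {\it If $f$ has multiplicity at least four, then $K(f)$ contains a nonabelian free group.}

\noindent{\bf Corollary 1.} {\it For such an $f$, every vanishing sphere is topologically isotopic to infinitely many vanishing spheres, no two of which are smoothly isotopic.}

\noindent So the smooth monodromy group is far from being a finite or central extension of the homological one, and a single vanishing class contains infinitely many smooth knot types of Lagrangian spheres. Our second result concerns the conjecture just mentioned.

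\noindent{\bf Theorem 4.} {\it Let $g(y,z)$ be an isolated plane curve singularity whose monodromy has an infinite orbit on the isotopy classes of simple closed curves in its Milnor fiber. Let $a,b\ge2$. If $p(y,z)$ vanishes to sufficiently high order and $f=x^a+g^b+p$ has an isolated critical point, then $\vf$ has infinite order, even if isotopies may move the boundary.}

\noindent In particular no power of this monodromy is a boundary twist. We will see that $\Var(\vf^d)=0$ for infinitely many of these singularities.

Both theorems come from one fact about Stein domains (Theorem 2). Let $\Sigma$ be a surface with boundary, and attach any Weinstein handles to $\Sigma\times S^1\times D^1$. Then the smooth isotopy class of the torus $\gamma\times S^1$ still determines the simple closed curve $\gamma\subset\Sigma$, even if the handles have killed the fundamental group.

The invariant that proves this is a chain level variant of the skein lasagna module of Morrison, Walker and Wedrich \cite{MWW}, in the form given to it by Manolescu and Neithalath \cite{MN}. Khovanov homology was used to detect exotic surfaces by Hayden and Sundberg \cite{HS} and exotic 4-manifolds by Ren and Willis \cite{RW}. We borrow the idea of a Kirby color from \cite{HRW}, the derived trace from \cite{GHW}, the filtration by through strands from \cite{CH}, the Legendrian estimate from \cite{Ng}, and the treatment of 1-handles from \cite{Ro2}. Our computation for tori is in the spirit of \cite{AF}. The additional step is Theorem 1, which says that in a Stein handlebody the leading term of a surface cannot be cancelled by an isotopy.

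\noindent\underline{Remark}: The bound on the multiplicity is sharp. For $x^3+y^3+z^3$ the group $G(f)$ is virtually nilpotent, by Looijenga's description of the discriminant \cite{Lo} and the smooth triviality of squared Dehn twists. We do not determine which singularities of multiplicity two or three satisfy the conclusion of Theorem 3, and we do not prove the conjecture of \cite{KLMM2} in general.

Isotopies are smooth unless stated otherwise. For Stein and Weinstein domains we refer to \cite{CE}. Recall that a Weinstein 2-handle is attached along a Legendrian knot with framing $\tb-1$.

\section{Tori in Stein domains}

\subsection{Khovanov complexes of Legendrian links}

In this section the coefficients are in $\FF=\mathbb Z/2$. Complexes have two gradings $i,j\in\frac12\mathbb Z$ with $\delta:=j-i$ an integer. The differential lowers $i$ by one and preserves $j$, so it raises $\delta$ by one. The shift $C\sh d$ raises $j$ by $d$. We write $C\ge d$ if $H(C)$ vanishes for $\delta<d$. By the long exact sequence,
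\begin{equation}\label{inj}
{\rm Cone}(C'\to C)\ge d\ \Longrightarrow\ H(C')\to H(C)\text{ is injective for }\delta\le d,
\end{equation}
and this map is then bijective for $\delta<d$.

We use Bar-Natan's category \cite{BN} of crossingless unoriented tangles and dotted cobordisms. A sphere is $0$, a dotted sphere is $1$, two dots on a component give $0$, and necks can be cut. All morphisms have $i=0$; a saddle has $j=1$ and a dot has $j=2$. A circle can be replaced by the space $V$ with basis $v_-,v_+$ of degrees $j=-1,1$. An undotted disc creates $v_-$, and the counit is the coefficient of $v_+$. A crossingless tangle without circles is a {\it matching}. Apart from the identity maps, all nonzero homogeneous morphisms between matchings have positive degree.

In the complex $\kh D$ of a diagram $D$, the two resolutions of a crossing are placed in bidegrees $\pm(\frac12,\frac12)$. For a positive braid generator $\sigma$ the differential goes from the cup-cap tangle $E$ to the identity. Up to regrading, this is Khovanov's complex of the mirror image. It is invariant under the second and third Reidemeister moves. A positive kink lowers $\delta$ by one and a negative kink raises it by one. Over $\FF$ the theory is functorial up to homotopy \cite{BN}, also for surfaces in $B^4$ \cite{MWW}.

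For an $(n,n)$-tangle $Y$ with closure $\hat Y$ we have $\Hom(1_n,Y)=\kh{\hat Y}\sh n$, where $1_n$ is the identity tangle. We also need the following observation.

\noindent$(*)$ {\it Attach $\sigma$ to two adjacent ends of a matching $Y$. If these ends are not joined by an arc, the result is a complex of two matchings with no shift in $\delta$. Otherwise it is $Y$ with a negative kink, so $\delta$ is raised by one.}

\begin{lem}[Ng \cite{Ng}]
Let $D$ be a diagram of a Legendrian link with components $L_s$, in which $L_s$ has blackboard framing $f_s$. Then $\kh D\ge\sum_s(\tb(L_s)-f_s)$.
\end{lem}
\begin{proof}
Both sides change equally under kinks, so we may take $D$ to be a front. The right side is then minus the number of right cusps. Read the front from left to right, keeping a complex of shifted matchings. A left cusp causes no shift, and by $(*)$ a crossing does not lower $\delta$. A right cusp closes at most one circle and so lowers $\delta$ by at most one.
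\end{proof}

For a positive braid word $\pi$ let $[\pi]$ be its complex, shifted equally in $i$ and $j$ so that the resolution $1_n$ lies in bidegree $(0,0)$. Then $1_n$ is a subcomplex. If $\Delta$ is the positive full twist, the union
$$
P_n:=\colim\,(1_n\to[\Delta]\to[\Delta^2]\to\cdots)
$$
is the categorified Jones--Wenzl projector \cite{CK,Ro1}. Its product, on either side, with a crossingless tangle having fewer than $n$ through strands is contractible. It lies in degrees $i\ge0$, and its terms with $i=1$ are tangles $E$.

\begin{lem}
Let $A_n:=\Hom(1_n,P_n)$. The cone of the unit $\FF\to A_n$ is $\ge2$.
\end{lem}
\begin{proof}
The unit is nonzero in the homology of each $\Hom(1_n,[\pi])$, since the differential into $\Hom(1_n,1_n)$ has image in positive degrees. It suffices to show that this homology has total dimension one in the range $\delta\le1$.

By braid relations and cyclic permutations, $\pi$ can be turned either into a word with no repeated generator or into a word $\pi'\sigma^2$ (see \cite{GP}, \S3.2). In the first case the closure is an unlink of $n-r$ circles with $r$ positive kinks. The homology is $V^{\otimes(n-r)}$ with lowest degree $\delta=0$, as required.

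In the second case the cone of $[\pi'\sigma]\to[\pi'\sigma^2]$ is $[\pi']E$ with $\delta$ raised by one. By $(*)$, $[\pi']E$ is built from matchings $Y\ne1_n$ with nonnegative shifts in $\delta$, and $\Hom(1_n,Y)\ge1$ for such $Y$. After applying $\Hom(1_n,-)$ the cone is therefore $\ge2$. We finish by induction on the length of $\pi$.
\end{proof}

\subsection{Cables and the trace category}

Fix an integer $N$. Consider crossingless tangles in a rectangle with at most $N$ ends on each of two opposite sides, and let $\B$ be the derived category of modules over their Bar-Natan category. Juxtaposition makes $\B$ monoidal with unit $\bigoplus_{n\le N}1_n$; tangles whose ends do not fit have product zero. We regard such categories as cocomplete stable $\infty$-categories, linear over the category $\V$ of complexes. Tensor products and coends are derived (see \cite{GR}, Chapter 1).

\begin{dfn}
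The trace of $\B$ is $\T:=\B\otimes_{\B\otimes\B^{op}}\B$, where $op$ refers to the product. We denote the natural functor $\B\to\T$ by $\tr$.
\end{dfn}

One thinks of $\tr Y$ as the closure of $Y$ in an annulus. These objects generate $\T$, and sliding around the annulus gives $\tr(YY')\simeq\tr(Y'Y)$. For a finite complex $Y$ the object $\tr Y$ is compact, and
\begin{equation}\label{hom}
\Hom(\tr Y,\tr Y')\simeq\int^a\Hom(aY,Y'a),
\end{equation}
the Hochschild complex over all crossingless tangles $a$ (cf. \cite{GHW}, \S6). Indeed, every tangle $a$ has a dual $a^\vee$, so $\B$ is rigid. Hence the multiplication $\B\otimes\B\to\B$ has a continuous right adjoint which is a functor of bimodules and takes the unit to $\int^a a^\vee\otimes a$ (\cite{GR}, Chapter 1, \S9). Tensoring this adjunction with $\B$ over $\B\otimes\B^{op}$ shows that $\tr$ has a continuous right adjoint, which takes $\tr Y'$ to $\int^a a^\vee Y'a$.

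For a link with $\mu$ components we use the $\mu$-th tensor powers of $\B$ and $\T$, and keep the same notation. The number of strands is then a multi-index $k$ with sum $|k|$, and $1_k$, $P_k$, $A_k$ are tensor products. Lemma 2 holds for $A_k$.

\begin{lem}
A link diagram $D$ defines a colimit preserving functor $\Phi_D:\T\to\V$ such that $\Phi_D(\tr Y)$ is the complex of the blackboard satellite of $D$ with pattern $Y$. The maps induced by the following cobordisms of cables are the images of morphisms of $\T$ that do not depend on $D$: an annulus, dotted or not, that creates two adjacent strands; an isotopy that exchanges two adjacent strands.
\end{lem}
\begin{proof}
Cut the ribbon of each component into rectangles, so that two rectangles overlap at each crossing and there are no other overlaps. Enclose each overlapping pair in a disc. Let $\B_\times$ be the derived category of tangles in this disc with ends on the four cutting arcs.

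Planar gluing is balanced along each cutting arc, already at the level of ordinary linear categories. It therefore gives a functor to $\V$ from the tensor product of the categories of all the pieces, taken over one copy of $\B$ for each cutting arc. A cyclic tensor product of copies of $\B$ over $\B$ is $\T$. So it is enough to construct
$$
\B\otimes\B\lra\B_\times,\qquad(a,b)\longmapsto\kh{a/b},
$$
commuting coherently with the four actions of $\B$. Here $a/b$ is the diagram in which $a$ lies over $b$.

For crossingless $a,b,a',b'$, the complex $\Hom(\kh{a/b},\kh{a'/b'})$ is, up to a shift in $j$, the complex of one crossingless link lying over another. These can be pulled apart by second Reidemeister moves, so the homology is concentrated in $i=0$. Thus the sums of $j$-shifts of the objects $\kh{a/b}$ form an ordinary linear category, which is preserved by the four actions. The desired functor on crossingless tangles is a module functor between ordinary categories, and no higher homotopies have to be chosen. Its structure maps are those of the sliding isotopies, and its axioms follow from functoriality. We extend it by colimits.

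The annulus is the composite of a birth, a slide of a turnback around the ribbon, and a saddle. The exchange consists in creating $\sigma\sigma^{-1}$, sliding $\sigma$ around the ribbon, and cancelling. Both composites are defined in $\T$. By construction $\Phi_D$ takes the slide of a turnback to its cobordism map. When $\sigma$ slides past a crossing of $D$ we get an equivalence between the complexes of two diagrams of one braid. Over $\FF$ such an equivalence is unique up to homotopy, so it too is the cobordism map.
\end{proof}

\subsection{The leading term of a surface}

Let $X$ be obtained from $B^4$ by attaching 2-handles along a blackboard framed diagram $D$, and write $\Phi=\Phi_D$. A closed oriented surface $S\subset X$ is {\it in position $k$} if it meets the $s$-th handle in $k_s$ parallel copies of the core. Then $S\cap B^4$ bounds the $k$-cable of $D$ and defines a class $z(S)$ in the homology of $\Phi(\tr1_k)$.

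\begin{dfn}
The leading term $\lambda(S)$ is the image of $z(S)$ in the homology of $\Phi(\tr P_k)$. We call $S$ extremal if $z(S)$ has degree $\delta=|k|$.
\end{dfn}

\begin{thm}
Suppose that the handles of $X$ are attached along a Legendrian link with framings $\tb-1$. Let $S$ and $S'$ be extremal surfaces in positions $k$ and $k'$, where $|k'|\le|k|$, and suppose that they are isotopic in $X$. If $k'\ne k$ then $\lambda(S)=0$, and if $k'=k$ then $\lambda(S)=\lambda(S')$.
\end{thm}
\begin{proof}
Take a generic isotopy, and choose $N$ larger than the number of its intersection points with the cocores at any time. We proceed in four steps.

1) {\it The invariant.} Let $U$ be the crossingless diagram of the unlink with $\mu$ components, and let $\Omega\in\T$ represent the functor $Y\mapsto\Phi_U(Y)^*$. The counit on $\Phi_U(\tr1_k)=V^{\otimes|k|}$ gives a morphism $\epsilon_k:\tr1_k\sh{-|k|}\to\Omega$. Put
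$$
[S]:=\Phi(\epsilon_k)\,z(S)\in H(\Phi(\Omega)).
$$
For an extremal surface this class has $\delta=0$.

The composite of $\epsilon_k$ with a morphism of Lemma 3 can be computed in the homology of unlinks. An exchange preserves $\epsilon_k$, an undotted annulus gives zero, and a dotted annulus gives the morphism $\epsilon$ of the smaller cable. These are the relations of \cite{MN}.

During the isotopy, $S\cap B^4$ changes by isotopies relative to the boundary, by exchanges of strands, and by the birth or death of two intersection points with a cocore. At a birth the old surface is joined by a tube to a new annulus. Cutting this neck gives two terms. The term with the dot on the annulus contributes the old class, and the other term contributes zero. Hence $[S]=[S']$.

2) {\it The filtration.} Let $\T_d$ be the subcategory generated under shifts and colimits by the $\tr1_n$ with $|n|\le d$. A $(k,k)$-matching $Y\ne1_k$ factors through fewer strands, so by sliding and induction $\tr Y\in\T_{|k|-1}$. Let $\Omega_d\to\Omega$ be the universal morphism from an object of $\T_d$. This is a finite filtration of $\Omega$. The cone $\Gamma_d$ of $\Omega_{d-1}\to\Omega_d$ lies in the right orthogonal ${\cal G}_d$ of $\T_{d-1}$ in $\T_d$.

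Let $|k|=d$. By (\ref{hom}), $\Hom(\tr1_n,\tr P_k)=\int^a\Hom(a,P_ka)$ vanishes as soon as $n_s<k_s$ for some $s$. The cone of $\tr1_k\to\tr P_k$ lies in $\T_{d-1}$. Hence the objects $\tr P_k$ with $|k|=d$ are mutually orthogonal compact generators of ${\cal G}_d$. If $\Lambda_k$ is the endomorphism algebra of $\tr P_k$, then
\begin{equation}\label{gr}
\Phi(\Gamma_d)\simeq\bigoplus_{|k|=d}\Phi(\tr P_k)\otimes_{\Lambda_k}\Hom(\tr1_k,\Gamma_d).
\end{equation}

3) {\it The three factors.} We claim that
$$
{\rm(a)}\ \ \Phi(\tr P_k)\ge d,\qquad
{\rm(b)}\ \ \bar\Lambda_k\ge1,\qquad
{\rm(c)}\ \ \Hom(\tr1_k,\Gamma_d)\simeq A_k\sh{-d},
$$
where a bar denotes the cone of the unit. Moreover, in (c) the morphism $\epsilon_k$ corresponds to the unit.

For (a), insert $m\ge1$ positive full twists into the cable of each component. One twist changes the framing of the cable from $\tb-1$ to $\tb$. So this link is realized by Legendrian push-offs with $m-1$ positive full twists inserted in their fronts. Each of its $d$ components has Thurston--Bennequin number one greater than its blackboard framing. Apply Lemma 1 and let $m\to\infty$.

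For (b), note that $\Lambda_k\simeq\int^a\Hom(a,P_ka)$ is the Hochschild trace of the endofunctor $a\mapsto P_ka$ of the category of $(k,k)$-tangles. This functor is the localization that kills the matchings other than $1_k$. Its image is the category of modules over ${\rm End}(P_k)\simeq A_k$. By cyclicity of the trace, $\Lambda_k$ is equivalent as a complex to the Hochschild complex of $A_k$. The latter has a filtration with quotients $A_k\otimes\bar A_k^{\otimes r}$, with $i$ raised by $r$. By Lemma 2 the $r$-th quotient is $\ge2r-r=r$. Thus $\Lambda_k\ge0$, and its homology in $\delta=0$ has dimension at most one. The unit is nonzero because $\Phi_U(\tr P_k)\ne0$. This proves (b).

For (c), consider the colimit preserving functor
$$
\Psi(Y):=\colim_m\Hom(\tr[\Delta^m]^\vee,Y),
$$
where $\Delta$ now consists of a full twist on each component. The cone of $[\Delta^m]^\vee\to1_k$ has trace in $\T_{d-1}$, so $\Psi(\Gamma_d)=\Hom(\tr1_k,\Gamma_d)$. By (\ref{hom}) and duality, $\Psi(\tr1_n)=\int^a\Hom(a,aP_k)=0$ for $|n|<d$. Therefore $\Psi(\Gamma_d)=\Psi(\Omega_d)=\Psi(\Omega)$. Composition followed by the counit is a perfect pairing between $\Hom(1_k,Y)$ and $\Hom(Y,1_k)$. It identifies $\Hom(\tr Y,\Omega)$ with $\Hom(Y,1_k)\sh{-d}$, and $\epsilon_k$ with the identity. Hence $\Psi(\Omega)=\colim\Hom(1_k,[\Delta^m])\sh{-d}=A_k\sh{-d}$.

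4) {\it Conclusion.} Compute (\ref{gr}) by the bar construction. Its $k$-th summand has an increasing filtration with quotients
$$
\Phi(\tr P_k)\otimes\bar\Lambda_k^{\otimes r}\otimes A_k\sh{-d},\qquad r\ge0,
$$
with $i$ raised by $r$. By step 3 all of them are $\ge0$. In particular $\Phi(\Gamma_d)\ge0$ for every $d$.

Now put $d=|k|$. By (\ref{inj}) the map $\Phi(\Omega_d)\to\Phi(\Omega)$ is injective on homology in $\delta=0$. Both $\epsilon_k$ and $\epsilon_{k'}$ factor through $\Omega_d$. So the equality $[S]=[S']$ holds already in $\Phi(\Omega_d)$, and hence in $\Phi(\Gamma_d)$. There $[S]$ is the image of $\lambda(S)\otimes1$ from the term $r=0$ of the $k$-th summand. By (\ref{inj}) again, the homology of this term injects in $\delta=0$. The component of $[S']$ in the same summand is zero if $k'\ne k$, and is the image of $\lambda(S')\otimes1$ if $k'=k$.
\end{proof}

\subsection{Product subdomains}

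Let $\Sigma$ be a compact connected oriented surface with boundary, presented as a disc $\Sigma_0$ with bands $R_1,\ldots,R_r$. Write $S^1$ as the union of two intervals $I$ and $J$. Then $\Sigma\times S^1$ has the 0-handle $\Sigma_0\times I$, the 1-handles $\Sigma_0\times J$ and $R_s\times I$, and the 2-handles $R_s\times J$. Multiplying by $D^1$ we get the {\it product decomposition} of $\Sigma\times S^1\times D^1$.

\begin{dfn}
An embedding of $\Sigma\times S^1\times D^1$ in a Stein domain $X$ is a product subdomain if, up to isotopy, its product decomposition is the beginning of a Weinstein handle decomposition of $X$ which induces the given contact structure on $\partial X$. For a simple closed curve $\gamma\subset\Sigma$ we put $T_\gamma:=\gamma\times S^1\times\{0\}$.
\end{dfn}

\begin{thm}
Let $\Sigma\times S^1\times D^1\subset X$ be a product subdomain, and let $\gamma,\gamma'$ be simple closed curves in $\Sigma$ that do not bound discs. If $T_\gamma$ and $T_{\gamma'}$ are isotopic in $X$, then $\gamma$ and $\gamma'$ are isotopic in $\Sigma$.
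\end{thm}
\begin{proof}
Isotope $\gamma$ so that it runs through the bands as few times as possible, say $k_s$ times through $R_s$. Then $\beta:=\gamma\cap\Sigma_0$ is a matching with $|k|$ arcs, and no arc has both ends on the same foot of a band. The pair $(k,\beta)$ determines $\gamma$. Define $(k',\beta')$ in the same way, and assume that $|k'|\le|k|$. We extend $k$ and $k'$ by zero to the other 2-handles of $X$.

1) {\it Cancelling the 1-handles.} We may suppose that all 2-handles are attached simultaneously, along a Legendrian link in the boundary of the union of the 0- and 1-handles. Draw the 1-handles as dotted circles, and attach a further 2-handle with framing $-m$ along a meridian of each. For large $m$ these are Weinstein handles, since any knot has Legendrian approximations with all sufficiently negative $\tb$. They cancel the 1-handles, leaving a Stein 4-ball whose boundary is tight and hence standard. Thus $X$ embeds in a handlebody $X^+$ to which Theorem 1 applies.

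Let $H$ be the union of the 0- and 1-handles of $\Sigma\times S^1$. The $k$-cable of the attaching link is $\partial(T_\gamma\cap H)$. It lies on $\partial H$ without crossings and has the surface framing. Its diagram in $X^+$ consists of crossingless arcs on the sphere $\partial(\Sigma_0\times I)$, together with a bundle of parallel strands joining the two feet of each 1-handle. Each bundle has an even number of strands and makes $m$ negative curls.

The torus meets the cross-section of $\Sigma_0\times J$ in $\beta$ and the cross-section of $R_s\times I$ in $1_{k_s}$. Hence $T_\gamma\cap B^4$ has the following movie. First $|k|$ circles are born. Then the matchings at the two feet of each 1-handle are pushed towards each other along the bundle. Finally they are joined by saddles, $2|k|$ in all. So $z(T_\gamma)$ has $\delta=-|k|+2|k|$, and $T_\gamma$ is extremal. The same holds for $T_{\gamma'}$.

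By Theorem 1 it now suffices to find, for large $m$, a functional on the homology of $\Phi(\tr P_k)$ which is $1$ on $\lambda(T_\gamma)$, and is $0$ on $\lambda(T_{\gamma'})$ if $k'=k$ and $\beta'\ne\beta$.

2) {\it Replacing the bundles.} We follow Rozansky \cite{Ro2}. The identity tangle of a bundle has a reduced bar resolution ${\cal R}\to1$. Its terms are split tangles $c\,\bar c'$, where $c$ and $c'$ are matchings of the ends on the two sides. Up to shifts in $j$, it begins with
$$
{\cal R}_0=\bigoplus_c c\,\bar c,\qquad
{\cal R}_1=\bigoplus_{c,c'}c\,\bar c'\otimes\Hom^{>0}(c,c').
$$
The map ${\cal R}_0\to1$ is given by saddles. The cone $Q$ of ${\cal R}\to1$ lies in degrees $i\ge0$ and kills all tangles without through strands.

Let $Z$ be the complex of one negative curl of the bundle, and let $Y$ be a crossingless tangle with $t$ through strands. Turnbacks slide through the curl. So $ZY$ is equivalent to a bounded complex consisting of one copy of $Y$ in degree $i=t^2/2$ and of tangles with fewer through strands. The number of through strands can drop only boundedly many times. It follows that $Z^m$ is equivalent to a complex whose terms with $t>0$ have $i\ge2m-{\rm const}$, and hence $QZ^m$ is concentrated in such degrees.

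For large $m$ we may therefore insert ${\cal R}$ in every bundle without changing the homology of $\Phi(\tr P_k)$ in degree $i=0$. After this insertion, each term can be retracted along the bundles to a crossingless link on the sphere, whose homology lies in $i=0$. Both ${\cal R}$ and $P_k$ lie in degrees $i\ge0$. Consequently the homology in degree $i=0$ is the cokernel of a map $C_1\to C_0$ given by planar cobordisms. Here $C_0$ is a sum over the choices of one matching for each 1-handle, placed at both of its feet, of the homology of the resulting link. The space $C_1$ is the similar sum with one term ${\cal R}_1$ or one term $E$ of $P_k$. We place $P_{k_s}$ next to a foot of $R_s\times I$.

3) {\it The functional.} The summand of $C_0$ for the choice $(\beta,1_{k_1},\ldots,1_{k_r})$ is $\Hom(\beta,\beta)$, up to a shift. By the movie in step 1, $\lambda(T_\gamma)$ is represented by its identity element. Consider the coefficient of this element. It vanishes on the representative of $\lambda(T_{\gamma'})$ if $\beta'\ne\beta$, and we have to show that it vanishes on the image of $C_1$.

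The terms ${\cal R}_1$ of the handle $\Sigma_0\times J$ contribute composites $\beta\to c\to\beta$ of morphisms of matchings, one of which has positive degree. These have positive degree.

All other contributions are composites $\beta\to Y\beta\to\beta$. Here $Y$ is a $(k_s,k_s)$-matching placed at one foot of $R_s$, and the second map is induced by a morphism $Y\to1_{k_s}$ of positive degree. If $Y=1_{k_s}$, the composite has positive degree. Otherwise $Y\beta$ has an arc with both ends on that foot. After its circles are removed it is a sum of shifted copies of a matching different from $\beta$, so the composite has positive degree again. Thus the coefficient descends to the cokernel.
\end{proof}

Product subdomains persist under two operations. The first is a smooth deformation of the Stein domain, by Gray's theorem. The second is the passage from a strictly pseudoconvex domain $W$ to a Stein domain $X$ in whose interior $W$ is holomorphically convex. Indeed, there is a strictly plurisubharmonic exhaustion that is negative on $W$ and positive outside a given neighborhood (\cite{Ho}, Theorem 5.1.6). Patching it with the defining functions of $W$ and $X$ shows that $X\setminus{\rm int}\,W$ is a Stein cobordism, which consists of Weinstein handles.

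Our examples come from the following construction. Let $g$ be a polynomial on a closed ball $B\subset\C^2$. Call $w\in\C$ {\it good} if the curve $g^{-1}(w)\cap B$ is smooth, connected and transverse to $\partial B$. Let $h(w)$ be a polynomial whose roots are simple and good. Let $\alpha$ be an arc of good values that joins two roots $w_1,w_2$ and avoids the others. For $a\ge2$ put
$$
X:=\{x^a=h(g(y,z)),\ (y,z)\in B\}.
$$
We make $\partial X$ strictly pseudoconvex by adding a small multiple of $|x|^2$ to $|y|^2+|z|^2$. Two lifts of $\alpha$ form a circle $\ell$ in the curve $x^a=h(w)$. A trivialization of $g$ over $\alpha$, with fiber $\Sigma$, gives an embedding $\Sigma\times\ell\subset X$.

\begin{lem}
The Stein domain $X$ has a product subdomain whose tori $T_\gamma$ are isotopic to the tori $\gamma\times\ell$.
\end{lem}
\begin{proof}
Near the curve $g=w_1$ there is a holomorphic vector field $\nu$ with $\nu(g)=1$. Choose open balls $B''\Subset B'\Subset B$ of nearly the same radius as $B$, and put $\Sigma'=g^{-1}(w_1)\cap B'$. For small $\eta$ the flow of $\nu$ embeds $\Sigma'\times\{|w-w_1|<\eta\}$ holomorphically in $B$, with $g=w$. The image contains $B''\cap\{|g-w_1|<\eta\}$.

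Moving $w_2$ along $\alpha$ is a deformation of $X$. We may thus assume that the disc $|w-w_1|<\eta$ contains $\alpha$ and no other root. Let $C$ be the part of $x^a=h(w)$ over this disc. Then $X$ contains the holomorphic product $\Sigma'\times C$, and this product contains the Runge open set
$$
O=X\cap\{(y,z)\in B'',\ |g-w_1|<\eta\}.
$$

Choose Morse exhaustions $\phi_1$ of $\Sigma'$ and $\phi_2$ of $C$ without local maxima. We require that $\{\phi_1\le3\}$ be a copy of $\Sigma$ inside $B''$, and that $\{\phi_2\le3\}$ be an annulus around $\ell$. The latter is possible because $\ell$ is homologically nontrivial in $C$. We also require that in these sets each function have one minimum, at level $0$, and all its saddles at level $1$. The functions can be taken strictly subharmonic: arrange this near the critical points, compose with a sufficiently convex function, and renormalize.

The function $\phi_1+\phi_2$ is strictly plurisubharmonic and its gradient flow is the product flow. Hence it induces the product decomposition on $W=\{\phi_1+\phi_2\le3\}$. For small $\eta$ we have $W\subset O$. The domain $W$ is holomorphically convex in $\Sigma'\times C$, hence in $O$, and hence in $X$.
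\end{proof}

\section{Milnor fibers of surface singularities}

\subsection{Kernel of the variation operator}

Homology has integer coefficients again. Let $g$ be the sum of $y^3+z^3$ and a generic polynomial of degree one, and let $B$ be a large ball. The fiber $\Sigma=g^{-1}(0)\cap B$ is a torus with three holes. A distinguished basis of type $D_4$ contains vanishing cycles $c_0,c_1,c_2$ such that $c_1$ and $c_2$ are disjoint, are not isotopic, and each meet $c_0$ once. Let $\tau_s$ be the Dehn twist along $c_s$.

Fix a small $\varepsilon>0$ and consider the family
$$
X_t:=\{x^2=(g-t)^2-\varepsilon^2,\ (y,z)\in B\}.
$$
By Lemma 4, with $\alpha=[-\varepsilon,\varepsilon]$, the domain $X_0$ has a product subdomain. Its tori are differences of vanishing cycles, like the Lagrangian tori of Keating \cite{Ke}.

\begin{lem}
For $s=0,1,2$ there are vanishing spheres $u_s^\pm\subset X_0$ of this family with
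$$
[u_s^+]-[u_s^-]=\pm[T_{c_s}],\qquad u_s^\pm\cdot T_\gamma=\pm\,c_s\cdot\gamma,
$$
such that the product $\rho_s$ of their Dehn twists, in a suitable order, takes $T_\gamma$ to $T_{\tau_s\gamma}$ up to isotopy.
\end{lem}
\begin{proof}
Let $t$ follow the vanishing path of $c_s$, go around the critical value $w_s$ at a distance much larger than $\varepsilon$, and return. The tori over the segments $[t-\varepsilon,t+\varepsilon]$ move continuously, and $T_\gamma$ returns as $T_{\tau_s\gamma}$. The loop encloses exactly two singular members of the family, at $t=w_s\mp\varepsilon$, and each has one node. Its monodromy is therefore a product of two Dehn twists.

For generic $t$ near $w_s$, the two vanishing spheres are the preimages of the thimbles of $g$ over the segments from $w_s$ to $t\pm\varepsilon$. Each is fibered by copies of $c_s$ over an arc in the curve $x^2=(w-t)^2-\varepsilon^2$, and this arc crosses $\ell$ once. This gives the intersection numbers. The copies of $c_s$ over the preimage of the triangle with vertices $w_s$ and $t\pm\varepsilon$ sweep out a 3-chain bounded by the two spheres and $T_{c_s}$.
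\end{proof}

\begin{lem}
If $f$ has multiplicity at least four, then $X_0$ embeds in $F$ so that its product subdomain is a product subdomain of $F$ and the $u_s^\pm$ are vanishing spheres of $f$.
\end{lem}
\begin{proof}
The substitution $x\mapsto x+g-t$ turns the equation of $X_t$ into the quartic equation $x^2+2x(g-t)+\varepsilon^2=0$. Add a small generic multiple of $x^4+y^4+z^4-1$. The leading form $q_0$ then has an isolated singularity, and the surface with $t=0$ is smooth. Its intersection with a large ball is a Stein deformation of the Milnor fiber of $q_0$. Its intersection with a fixed large set $\{|x|\le{\rm const}\}\times B$ is holomorphically convex and is a small deformation of $X_0$. The nodes in the family persist, and only terms of degree less than four depend on $t$. So the lemma holds for $q_0$.

Quartic forms with an isolated singularity form a connected family. Along a path in this family the Milnor fibers deform as Stein domains, and vanishing spheres are carried to vanishing spheres. Thus the lemma holds for all such forms.

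For a general $f$, choose a small quartic form $q$ such that the quartic part $q_1$ of $f+q$ has an isolated singularity. For small $r>0$ the surface $f+q=r^4$, in a Milnor ball of $f$, is a Stein deformation of $F$. Fix a large $R$. The part of this surface in the ball of radius $Rr$ is holomorphically convex. After rescaling it converges to the Milnor fiber of $q_1$ as $r\to0$. Vanishing spheres of an adjacent singularity are vanishing spheres of $f$ \cite{AGV}, and the lemma follows.
\end{proof}

\begin{thm}
If $f$ has multiplicity at least four, then $K(f)$ contains a nonabelian free group.
\end{thm}
\begin{proof}
By Lemma 6 we can regard the $\rho_s$ as elements of $G(f)$. Put
$$
\omega=(\rho_1\rho_2^{-1})^3,\qquad\rho'=\omega\rho_0\omega^{-1},\qquad c'=(\tau_1\tau_2^{-1})^3c_0.
$$
Then $\rho'$ acts on the tori as the twist $\tau'$ along $c'$ acts on curves. The geometric intersection number of $c_0$ and $c'$ is at least two (\cite{Iv}, Lemma 4.2). Hence $\tau_0$ and $\tau'$ generate a free group of rank two (\cite{FM}, Theorem 3.14). A nontrivial word in them cannot commute with both generators, so it moves $c_0$ or $c'$. By Theorem 2 the same word in $\rho_0$ and $\rho'$ changes the isotopy class of a torus in $F$. So $\rho_0$ and $\rho'$ generate a free group $\Pi$ of rank two.

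Next we compute the variations. Put $e=[T_{c_0}]$, $u=[u_0^-]$, $e'=\omega_*e$ and $u'=\omega_*u$. The algebraic intersection number of $c_0$ with $(\tau_1\tau_2^{-1})^{\pm3}c_0$ is
$$
\pm3\bigl((c_0\cdot c_1)^2-(c_0\cdot c_2)^2\bigr)=0.
$$
By Lemma 5, $e$ and $e'$ are therefore orthogonal to all four classes $e,e',u,u'$. Orient $e$ so that $[u_0^+]=u+e$. The Picard--Lefschetz formula gives
$$
\Var(\rho_0)z\equiv\pm(z\cdot e)\,u\pmod{\mathbb Ze},
$$
and $\Var(\rho_0)z=0$ if $z$ is orthogonal to $e$ and $u$. The same holds for $\rho'$, $e'$ and $u'$.

As in \cite{KK}, a diffeomorphism $\kappa$ acts on the homology $H_2(F)\oplus H_2(F,\partial F)$ of the double by $(v,z)\mapsto(\kappa_*v+\Var(\kappa)z,z)$. By the formulas above, $\Pi$ acts trivially on the three quotients of the filtration
$$
0\subset\sh{e,e'}\subset\sh{e,e',u,u'}\subset H_2(F)\oplus H_2(F,\partial F).
$$
Hence $[\Pi,[\Pi,\Pi]]$ acts trivially and lies in $K(f)$. This is a nonabelian free group.
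\end{proof}

\begin{cor}
If $f$ has multiplicity at least four, every vanishing sphere is topologically isotopic to infinitely many vanishing spheres, no two of which are smoothly isotopic.
\end{cor}
\begin{proof}
The group $G(f)$ acts transitively on the isotopy classes of unoriented vanishing spheres, since the discriminant is irreducible \cite{AGV}. Suppose that one orbit of the normal subgroup $K(f)$ is finite. Then all its orbits are finite, and a subgroup of finite index in $K(f)$ fixes the classes of the spheres of a distinguished basis. This subgroup commutes with their Dehn twists, which generate $G(f)$. It is therefore abelian, contrary to Theorem 3. So every orbit of $K(f)$ is infinite. The spheres in one orbit are topologically isotopic by \cite{OP}.
\end{proof}

\subsection{Periodicity and the order of the monodromy}

We now turn to the monodromy $\vf$ itself. Here it is the monodromy of a plane curve that acts on $\Sigma$.

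\begin{thm}
Let $g(y,z)$ be an isolated plane curve singularity whose monodromy $\psi$ has an infinite orbit on the isotopy classes of simple closed curves in its Milnor fiber $\Sigma$. Let $a,b\ge2$. If $p(y,z)$ vanishes to sufficiently high order and $f=x^a+g^b+p$ has an isolated critical point, then $\vf$ has infinite order, even if isotopies may move the boundary.
\end{thm}
\begin{proof}
We take $g$ and $p$ to be polynomials. Let $B_r\subset\C^2$ be the ball of radius $r$. A positive semialgebraic function of $r$ is bounded below by a power of $r$ near zero. So there is an $L$ such that, for small $r$, all values $0<|w|\le r^L$ are good for $g$ on $B_r$.

Put $g_s=g^b+sp$ for $0\le s\le1$, and let $|t|=r^{bL}$. The curve $g_0=t$ is smooth in $B_r$ and transverse to $\partial B_r$. This means that
$$
|g_0-t|+|dg_0|\ \text{ on }B_r,\qquad
|g_0-t|+|\bar z\,\partial_yg_0-\bar y\,\partial_zg_0|\ \text{ on }\partial B_r
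$$
are positive. By semialgebraicity both are at least $r^{L'}$ for some $L'$. If $p$ has order greater than $L'+1$ and $r$ is small, they remain positive when $g_0$ is replaced by $g_s$. Hence the domains
$$
X_{s,t}:=\{x^a+g_s=t,\ (y,z)\in B_r\}
$$
form a smooth family over $[0,1]\times\{|t|=r^{bL}\}$.

The Milnor fibers of $f$ can be taken to be $\{f=t,\ (y,z)\in B_{r_0}\}$ with $r_0\gg r$ fixed. The $X_{1,t}$ form a subbundle of holomorphically convex domains in them. This subbundle is isomorphic to the bundle of the $X_{0,t}$.

Apply Lemma 4 to $X_{0,t}$, with $h(w)=t-w^b$ and with $\alpha$ the arc of the circle $|w|=r^L$ between two consecutive roots. We get a product subdomain of $X_{0,t}$, hence of $X_{1,t}$, and hence of $F$. Now rotate $(x,w,t)$ to $(e^{ib\theta}x,e^{ia\theta}w,e^{iab\theta}t)$, where $0\le\theta\le2\pi$. The circle $\ell$ returns to itself, while $t$ makes $ab$ turns and $\alpha$ makes $a$ turns around the origin. Following the tori over $\ell$, we see that $\vf^{ab}$ takes $T_\gamma$ to $T_{\psi^a\gamma}$ up to isotopy. Choose $\gamma$ with an infinite orbit under $\psi$. By Theorem 2 the tori $\vf^{abm}(T_\gamma)$, $m\in\mathbb Z$, are pairwise non-isotopic.
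\end{proof}

\noindent{\tt Example:} The hypothesis on $g$ holds for every irreducible germ with at least two Puiseux pairs, since a power of $\psi$ is then a multitwist which is nontrivial along a curve not parallel to the boundary \cite{AC}. Take
$$
g=(y^2-z^3)^2-4yz^5-z^7,\qquad f=x^2+g^2+(y^2-z^3)z^m,\qquad m\gg0.
$$
The branch $g=0$ is parametrized by $z=s^4$, $y=s^6+s^7$. On it $p=(y^2-z^3)z^m$ has the odd order $4m+13$, so $g^2+p$ is irreducible. By L\^e's theorem \cite{Le} the homological monodromy of this curve has finite order, and so does that of its suspension $f$. The link $\partial F$ is the double branched cover of a knot, so it is a rational homology sphere. These two facts imply that $\Var(\vf^d)=0$ for some $d>0$ (see \cite{KK}, \S3.1). Thus $\vf^d$ is pseudo-isotopic and topologically isotopic to the identity, and the cyclic covers of $S^5$ branched along $\partial F$ are periodic. Nevertheless, by Theorem 4, no nonzero power of $\vf$ is smoothly isotopic to the identity.

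\begin{thebibliography}{99}
\parskip=0mm

\bibitem{AC} N. A'Campo, {\it Sur la monodromie des singularit\'es isol\'ees d'hypersurfaces complexes}, Invent. Math. 20 (1973).

\bibitem{AGV} V. Arnold, S. Gusein-Zade, A. Varchenko, {\it Singularities of Differentiable Maps II}, Birkh\"auser, 1988.

\bibitem{AF} M. Asaeda, C. Frohman, {\it A note on the Bar-Natan skein module}, Internat. J. Math. 18 (2007).

\bibitem{BN} D. Bar-Natan, {\it Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9 (2005).

\bibitem{CE} K. Cieliebak, Y. Eliashberg, {\it From Stein to Weinstein and Back}, AMS, 2012.

\bibitem{CH} B. Cooper, M. Hogancamp, {\it An exceptional collection for Khovanov homology}, Algebr. Geom. Topol. 15 (2015).

\bibitem{CK} B. Cooper, V. Krushkal, {\it Categorification of the Jones--Wenzl projectors}, Quantum Topol. 3 (2012).

\bibitem{DK} A. Durfee, L. Kauffman, {\it Periodicity of branched cyclic covers}, Math. Ann. 218 (1975).

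\bibitem{FM} B. Farb, D. Margalit, {\it A Primer on Mapping Class Groups}, Princeton, 2012.

\bibitem{GR} D. Gaitsgory, N. Rozenblyum, {\it A Study in Derived Algebraic Geometry I}, AMS, 2017.

\bibitem{GP} M. Geck, G. Pfeiffer, {\it Characters of Finite Coxeter Groups and Iwahori--Hecke Algebras}, Oxford, 2000.

\bibitem{GHW} E. Gorsky, M. Hogancamp, P. Wedrich, {\it Derived traces of Soergel categories}, arXiv:2002.06110.

\bibitem{HS} K. Hayden, I. Sundberg, {\it Khovanov homology and exotic surfaces in the 4-ball}, J. Reine Angew. Math. 809 (2024).

\bibitem{HRW} M. Hogancamp, D. Rose, P. Wedrich, {\it A Kirby color for Khovanov homology}, arXiv:2210.05640.

\bibitem{Ho} L. H\"ormander, {\it An Introduction to Complex Analysis in Several Variables}, North-Holland, 1990.

\bibitem{Iv} N. Ivanov, {\it Subgroups of Teichm\"uller Modular Groups}, AMS, 1992.

\bibitem{KK} L. Kauffman, N. Krylov, {\it Kernel of the variation operator and periodicity of open books}, Topology Appl. 148 (2005).

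\bibitem{Ke} A. Keating, {\it Lagrangian tori in four-dimensional Milnor fibres}, Geom. Funct. Anal. 25 (2015).

\bibitem{KLMM1} H. Konno, J. Lin, A. Mukherjee, J. Mu\~noz-Ech\'aniz, {\it On four-dimensional Dehn twists and Milnor fibrations}, arXiv:2409.11961.

\bibitem{KLMM2} H. Konno, J. Lin, A. Mukherjee, J. Mu\~noz-Ech\'aniz, {\it The monodromy diffeomorphism of weighted singularities and Seiberg--Witten theory}, arXiv:2411.12202.

\bibitem{KLMM3} H. Konno, J. Lin, A. Mukherjee, J. Mu\~noz-Ech\'aniz, {\it Constraints on Lefschetz fibrations with four-dimensional fibers from Seiberg--Witten theory}, preprint, 2025.

\bibitem{Le} L\^e D. T., {\it Sur les n\oe uds alg\'ebriques}, Compositio Math. 25 (1972).

\bibitem{Lo} E. Looijenga, {\it On the semi-universal deformation of a simple-elliptic hypersurface singularity II}, Topology 17 (1978).

\bibitem{MN} C. Manolescu, I. Neithalath, {\it Skein lasagna modules for 2-handlebodies}, J. Reine Angew. Math. 788 (2022).

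\bibitem{MWW} S. Morrison, K. Walker, P. Wedrich, {\it Invariants of 4-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. 26 (2022).

\bibitem{Ng} L. Ng, {\it A Legendrian Thurston--Bennequin bound from Khovanov homology}, Algebr. Geom. Topol. 5 (2005).

\bibitem{OP} P. Orson, M. Powell, {\it Mapping class groups of simply connected 4-manifolds with boundary}, arXiv:2207.05986.

\bibitem{RW} Q. Ren, M. Willis, {\it Khovanov homology and exotic 4-manifolds}, arXiv:2402.10452.

\bibitem{Ro1} L. Rozansky, {\it An infinite torus braid yields a categorified Jones--Wenzl projector}, Fund. Math. 225 (2014).

\bibitem{Ro2} L. Rozansky, {\it A categorification of the stable $SU(2)$ Witten--Reshetikhin--Turaev invariant of links in $S^2\times S^1$}, arXiv:1011.1958.

\bibitem{St} J. Stevens, {\it Periodicity of branched cyclic covers of manifolds with open book decomposition}, Math. Ann. 273 (1986).

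\end{thebibliography}
\end{document}
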